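\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}

\begin{document}

\title[Boundedness of the Miller--Morita--Mumford classes]{Configuration spaces and boundedness of the Miller--Morita--Mumford classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Morita's conjecture that every Miller--Morita--Mumford class is represented by a bounded cocycle. The proof uses the configuration space of two points on the surface, and bounds the norm of each class by a constant times the square of the genus. It follows that the stable cohomology of the mapping class group is bounded. We also treat marked and non-orientable surfaces, and give criteria for unstable classes.
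\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, and $\Mod_g$ its mapping class group. Cohomology has real coefficients unless stated otherwise. If $\pi\colon E\to B$ is an oriented $\Sigma_g$-bundle and $e$ is the Euler class of its vertical tangent bundle, the \emph{Miller--Morita--Mumford classes} are the fiber integrals
\[ \kappa_n=\pi_!(e^{n+1})\in H^{2n}(B), \qquad n\geq 1. \]
They define classes in $H^{2n}(\Mod_g)$ \cite{Miller,Mor87}. A class $u$ is \emph{bounded} if some bounded cocycle represents it, and $\|u\|$ denotes its norm (see Section \ref{subsec:bdd}).

For odd $n$, the class $\kappa_n$ is a characteristic class of the flat symplectic bundle with fiber $H^1(\Sigma_g)$, so it is bounded by a theorem of Gromov \cite{Gromov}. In \cite{Mor88}, Morita showed that all the $\kappa_n$ vanish on amenable subgroups, and conjectured that they are all bounded. Bowden \cite{Bowden} proved the weaker statement that they are hyperbolic in the sense of Gromov. To our knowledge, the conjecture has remained open for every even $n$. We prove it in the following quantitative form. Put $m(n)=1$ for odd $n$ and $m(n)=2$ for even $n$.

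\begin{thm}\label{thm:main}
For every $n\geq 1$ there is a constant $C_n$ such that, for all $g\geq 2$, the class $\kappa_n\in H^{2n}(\Mod_g)$ is bounded and
\[ \|\kappa_n\|\leq C_n\, g^{m(n)}. \]
Moreover, $\|\kappa_n\|\geq g/C_n$ for all sufficiently large $g$.
\end{thm}

The theorem gives a Milnor--Wood inequality for all characteristic numbers of surface bundles, and it accounts for the whole stable cohomology.

\begin{cor}\label{cor:MW}
Let $B$ be a closed oriented manifold of dimension $2(n_1+\dots+n_r)$ with simplicial volume $\|B\|$. Every oriented $\Sigma_g$-bundle over $B$ satisfies
\[ |\langle \kappa_{n_1}\cdots\kappa_{n_r},[B]\rangle|\leq \|B\|\prod_{i=1}^r C_{n_i}\,g^{m(n_i)}. \]
\end{cor}

\begin{cor}\label{cor:stable}
The comparison map $H_b^k(\Mod_g)\to H^k(\Mod_g)$ is surjective if $3k\leq 2g-2$.
\end{cor}

Configuration spaces also appear in Kimura's paper \cite{Kimura} on the Gambaudo--Ghys construction \cite{GG}. Brandenbursky and Marcinkowski \cite{BM} obtain bounded classes on a transformation group by following one point of the manifold, which gives nothing for the disk. Kimura follows several points, so that a braid group replaces the fundamental group, and integrates over the configuration space. Similarly, in our proof one point detects the odd classes, and the braiding of two points detects the even ones.

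A general surface bundle has no invariant measure on its fibers, and we use fiber integration rather than integration against the area. Fiber integration does not preserve boundedness in general. It does here because our integral is a signature, the kind of invariant that Gambaudo and Ghys originally averaged.

The signature is that of a branched cover of the type introduced by Kodaira, Atiyah and Hirzebruch \cite{Kodaira,Atiyah,Hirz}, and described through surface braid groups in \cite{CP}. Morita \cite{Mor87} used such covers to show that the $\kappa_n$ are non-zero. Signature classes of other representations of mapping class groups are studied in \cite{DE}. To pass from signatures to norms, we use Gaifullin's realization of cycles \cite{Gai08,Gai13}.

Other surfaces can be reduced to Theorem \ref{thm:main}. Let $\Mod_{g,r}$ be the pure mapping class group with $r$ marked points, and $\psi_i$ the Euler class of the cotangent plane at the $i$-th point. Let $N_h$ be the closed non-orientable surface of genus $h$, and $\zeta_n\in H^{4n}(\Mod(N_h))$ the classes of \cite{Wahl08}.

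\begin{thm}\label{thm:other}
For $g\geq2$, every polynomial in the classes $\kappa_n$ and $\psi_i$ is bounded on $\Mod_{g,r}$. For $h\geq 3$, every polynomial in the classes $\zeta_n$ is bounded on $\Mod(N_h)$. In both cases, the comparison map is surjective in any given degree once the genus is large enough.
\end{thm}

Finally, we consider classes outside the stable range. For $2g-2+r>0$, we identify $H^*(\Mod_{g,r})$ with the cohomology of the coarse moduli space $\M_{g,r}$, and write $\Mbar_{g,r}$ for the Deligne--Mumford compactification.

\begin{thm}\label{thm:unstable}
\textup{(1)} Every bounded class in $H^k(\M_{g,r})$ extends to $\Mbar_{g,r}$.

\textup{(2)} For $k\geq 3$, every class in the image of $H^k_c(\M_{g,r})\to H^k(\M_{g,r})$ is bounded.
\end{thm}

\begin{cor}\label{cor:unstable}
For $2\leq g\leq 7$, the bounded classes in $H^*(\Mod_g)$ are exactly the polynomials in the $\kappa_n$. For $g=3$, $g=5$ and $g\geq 7$, there are unbounded classes in $H^{4g-6}(\Mod_g)$.
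\end{cor}

We leave two questions open: whether $\|\kappa_n\|$ grows linearly in $g$ for even $n$, and whether the converse of Theorem \ref{thm:unstable}(1) holds.

\section{Preliminary}

\subsection{Bounded classes}\label{subsec:bdd}
For a space $Z$ and $u\in H^k(Z)$, let $\|u\|\in[0,\infty]$ be the infimum of the supremum norms of the singular cocycles representing $u$. Thus $u$ is bounded if and only if $\|u\|<\infty$. For a group $G$ we take $Z=BG$; group cochains give the same norm. Pullback does not increase the norm, and $\|uv\|\leq\|u\|\|v\|$ for bounded classes. We write $|z|_1$ for the $\ell^1$-norm of a singular chain.

\begin{lem}\label{lem:dual}
Let $u\in H^k(Z)$. If $|\langle u,z\rangle|\leq C|z|_1$ for every integral singular $k$-cycle $z$, then $\|u\|\leq C$.
\end{lem}
\begin{proof}
By scaling, the inequality holds for rational cycles. A real cycle is a limit of rational cycles supported on the same simplices, so it holds for real cycles. By the Hahn--Banach theorem, $z\mapsto\langle u,z\rangle$ extends to a cochain of norm at most $C$. This cochain vanishes on boundaries and agrees with $u$ on cycles, so it is a cocycle representing $u$.
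\end{proof}

\begin{lem}\label{lem:average}
If $\theta\colon G\to G'$ has finite kernel and its image has finite index, then $\|\theta^*u\|=\|u\|$ for all $u\in H^k(G')$.
\end{lem}
\begin{proof}
Average a homogeneous cochain on $G$ over $\ker\theta$ in each variable, and then apply the normalized transfer from $\theta(G)$ to $G'$. This is a cochain map of norm at most one, and it induces a left inverse of $\theta^*$.
\end{proof}

\subsection{Braid groups and surface bundles}\label{subsec:braid}
Write $\Sigma=\Sigma_g$. The configuration space $X_2(\Sigma)$ is the complement of the diagonal in $\Sigma\times\Sigma$, and $P=\pi_1(X_2(\Sigma))$ is the pure braid group on two strands. For a $\Sigma$-bundle $E\to B$, let $D\subset E\times_BE$ be the diagonal and put
\[ X_2(E)=(E\times_BE)\setminus D. \]
This is a bundle over $B$ with fiber $X_2(\Sigma)$. It is also a bundle over $E$ whose fiber is a once-punctured surface. Under $D\cong E$, the normal bundle of $D$ is the vertical tangent bundle.

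By \cite{EE}, the space $B\Diff^+(\Sigma)$ is a model for $B\Mod_g$. Let $E_0$ be the universal bundle and $\Lambda=\pi_1(X_2(E_0))$. The base is aspherical, so we have an exact sequence
\[ 1\to P\to\Lambda\to\Mod_g\to1. \]
For the same reason, $\pi_1(\Sigma\times\Sigma)$ injects into the fundamental group of the fiber square of $E_0$. Both injectivity statements pass to pullbacks. Hence, for any oriented $\Sigma$-bundle $E$ over a connected manifold $B$, the five lemma gives
\begin{equation}\label{eq:pullback}
\pi_1(X_2(E))=\pi_1(B)\times_{\Mod_g}\Lambda .
\end{equation}
Moreover, $\pi_1(X_2(E))\to\pi_1(E\times_BE)$ is surjective, with the same kernel as $P\to\pi_1(\Sigma\times\Sigma)$.

\subsection{Signatures}\label{subsec:sign}
Let $L$ be the Hirzebruch class. It is stable and multiplicative, and it equals $x/\tanh x$ on an oriented plane bundle with Euler class $x$.

Let $Y$ be a closed oriented smooth $4l$-manifold and $\tau$ an orientation-preserving smooth involution. Choose a $\tau$-invariant orthogonal splitting $H^{2l}(Y)=H^+\oplus H^-$ into positive and negative definite subspaces, and put $\sign(\tau,Y)=\tr(\tau|H^+)-\tr(\tau|H^-)$. We need the signature theorem and its equivariant version.

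\begin{thm}[{\cite[Section 6]{AS}, \cite{Hirz}}]\label{thm:sign}
We have $\sign(Y)=\langle L(Y),[Y]\rangle$. If the fixed set $F$ of $\tau$ is an oriented submanifold of codimension two with normal Euler class $x$, then
\[ \sign(\tau,Y)=\langle L(F)\tanh x,[F]\rangle. \]
\end{thm}

Both signatures are bounded in absolute value by $b(Y)=\dim H^*(Y)$. To estimate this number, let $\nu(Z)$ be the least number of cells in a CW complex homotopy equivalent to $Z$. Then $b(Z)\leq\nu(Z)$. For a fiber bundle, induction over the cells of the base gives
\begin{equation}\label{eq:cells}
\nu(\text{total space})\leq\nu(\text{base})\cdot\nu(\text{fiber}).
\end{equation}
This applies in particular to finite coverings.

\section{Construction on the configuration space}

Here we turn the braiding of two points into an involution on a closed manifold. We set $d=2^{4g}$.

\subsection{The winding number $w$}
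On the disk, a pure braid on two strands has a winding number. On $\Sigma$, a version of it exists modulo two on a subgroup of finite index.

Let $\widehat\Sigma\to\Sigma$ be the covering with group $H_1(\Sigma;\ZZ/2)$. Then $S=\widehat\Sigma\times\widehat\Sigma$ is a $d$-sheeted covering of $\Sigma\times\Sigma$. Let $T\subset S$ be the preimage of the diagonal, and put
\[ K=\pi_1(S\setminus T)=\ker\bigl(P\to H_1(\Sigma\times\Sigma;\ZZ/2)\bigr). \]
The group $K$ is finitely generated and has index $d$ in $P$. It is normal in $\Lambda$, because it is the preimage of a characteristic subgroup of $\pi_1(\Sigma\times\Sigma)$.

\begin{lem}\label{lem:winding}
There is a homomorphism $w\colon K\to\ZZ/2$ that is non-zero on a meridian of every component of $T$.
\end{lem}
\begin{proof}
Use coefficients in $\ZZ/2$. The map $\widehat\Sigma\to\Sigma$ induces zero on $H^1$ by definition, and on $H^2$ because its degree is even. By the K\"unneth formula, $H^2(\Sigma\times\Sigma)\to H^2(S)$ is zero. In the Gysin sequence
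\[ H^1(S\setminus T)\to H^0(T)\to H^2(S), \]
the first map evaluates a class on the meridians. The second sends $1$ to the pullback of the class dual to the diagonal, which is zero. Any preimage of $1$ is a suitable $w$.
\end{proof}

\subsection{The group $G$ and the manifold $Y$}
Fix $w$ and put $N=\ker w$. The group $\Lambda$ permutes the finitely many subgroups of index two in $K$, so the normalizer $\Lambda_0$ of $N$ has finite index in $\Lambda$. Define
\[ G=\Lambda_0/N, \]
and let $\theta\colon G\to\Mod_g$ be the natural map. Its kernel $(\Lambda_0\cap P)/N$ is finite, and its image has finite index.

\begin{lem}\label{lem:cover}
Let $B$ be a closed connected oriented smooth manifold, $\phi\colon\pi_1(B)\to G$ a homomorphism, and $E\to B$ a smooth oriented $\Sigma$-bundle with monodromy $\theta\circ\phi$. There are a closed oriented smooth manifold $Y$ of dimension $\dim B+4$ and an orientation-preserving smooth involution $\tau$ of $Y$, whose fixed set $F$ has the following properties.
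\begin{enumerate}
\item $Y\setminus F$ is a $2d$-sheeted covering of $X_2(E)$.
\item There is a $d$-sheeted covering $p\colon F\to E$. The normal bundle of $F$ is an oriented plane bundle with real Euler class $p^*e/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Using \eqref{eq:pullback}, define subgroups of $\pi_1(X_2(E))$ by
\[ H=\{(\beta,\lambda)\in\pi_1(B)\times\Lambda_0\mid \phi(\beta)=\lambda N\},\qquad H'=HK. \]
Both surject onto $\pi_1(B)$, and $H\cap P=N$, $H'\cap P=K$. Hence $H'$ has index $d$ in $\pi_1(X_2(E))$, and $H$ has index two in $H'$.

The kernel of $\pi_1(X_2(E))\to\pi_1(E\times_BE)$ lies in $K$. So the covering defined by $H'$ extends to an unbranched $d$-sheeted covering $W\to E\times_BE$. Let $D'\subset W$ be the preimage of $D$. The pair $(W,D')$ is a bundle over $B$ with fiber $(S,T)$.

The subgroup $H$ defines a double covering of $W\setminus D'$, whose restriction to the fiber is given by $w$. Since $B$ is connected, every component of $D'$ meets this fiber. By Lemma \ref{lem:winding}, the covering is therefore non-trivial on every meridian of $D'$. Thus it extends to a double covering $Y\to W$ branched along $D'$, which has the form $z\mapsto z^2$ on normal disks.

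Let $\tau$ be the deck involution. Its fixed set maps diffeomorphically to $D'$, which is a $d$-sheeted covering of $D\cong E$. The square of its normal bundle, as a complex line bundle, is the normal bundle of $D'$. This proves (1) and (2).
\end{proof}

\section{Proof of main result}
Theorem \ref{thm:main} rests on the following estimate for the group $G$.

\begin{lem}\label{lem:key}
For every $n\geq1$ there is a constant $C_n$, independent of $g$, such that
\[ |\langle\theta^*\kappa_n,z\rangle|\leq C_n\,g^{m(n)}\,|z|_1 \]
for every integral singular $2n$-cycle $z$ in $BG$.
\end{lem}

We first deduce the theorem and its corollaries.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmas \ref{lem:key}, \ref{lem:dual} and \ref{lem:average} give $\|\kappa_n\|=\|\theta^*\kappa_n\|\leq C_ng^{m(n)}$.

For the lower bound, let $\Mod_h^1$ be the mapping class group of the surface of genus $h$ with one boundary component. We use two facts from \cite{Miller,Mor87}. First, $\kappa_n\neq0$ on $\Mod_h^1$ for some $h=h(n)$; its norm $c$ is then positive, since it pairs non-trivially with some cycle. Second, $\kappa_n$ is additive over disjoint subsurfaces. Embed $\lfloor g/h\rfloor$ disjoint copies of this surface in $\Sigma_g$. The diagonal homomorphism $\Mod_h^1\to\Mod_g$ pulls $\kappa_n$ back to $\lfloor g/h\rfloor\kappa_n$. Thus $\|\kappa_n\|\geq c\lfloor g/h\rfloor$ on $\Mod_g$, and it remains to enlarge $C_n$.
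\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:MW} and \ref{cor:stable}]
The norm is submultiplicative, and a bounded class $u$ satisfies $|\langle u,[B]\rangle|\leq\|u\|\|B\|$. This gives Corollary \ref{cor:MW}. By the Madsen--Weiss theorem \cite{MW} and homological stability (see \cite{Wahl13}), $H^k(\Mod_g)$ is spanned by monomials in the $\kappa_n$ when $3k\leq2g-2$. This gives Corollary \ref{cor:stable}.
\end{proof}

It remains to prove Lemma \ref{lem:key}. We replace the cycle by a manifold in Section \ref{sec:real}, compute a signature over that manifold in Section \ref{sec:calc}, and combine the two in Section \ref{sec:key}.

\subsection{Construction of the base manifold}\label{sec:real}
The next lemma is due to Gaifullin \cite{Gai08,Gai13}. We include his construction because we need to count its cells.

\begin{lem}\label{lem:real}
For every $k\geq2$ there is a constant $D_k$ with the following property. For any non-zero integral singular $k$-cycle $z$ in a space $Z$, there are an integer $q\geq1$, a closed oriented stably parallelizable smooth $k$-manifold $B$, and a map $f\colon B\to Z$ such that
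\[ f_*[B]=q[z],\qquad \nu(B)\leq D_k\,q\,|z|_1. \]
The manifold $B$ may be disconnected.
\end{lem}
\begin{proof}
Write the barycentric subdivision of $z$ as $\sum_{a\in A}\epsilon_a\sigma_a$, where $\epsilon_a=\pm1$ and $|A|=(k+1)!\,|z|_1$. We parametrize each simplex so that its $i$-th vertex is the barycenter of an $i$-dimensional face. For $i<k$, the $i$-th faces cancel in pairs. Since the sum is a cycle, the $k$-th faces cancel as well.

Let $\Omega$ be the set of non-empty proper subsets of $\{0,\dots,k\}$. For $\omega\in\Omega$, let $\Delta_\omega$ be the face of $\Delta^k$ with these vertices. The cancellation above gives $\sum_a\epsilon_a\,\sigma_a|_{\Delta_\omega}=0$. Hence the set $J_\omega$ of involutions $\lambda$ of $A$ satisfying
\[ \epsilon_{\lambda a}=-\epsilon_a,\qquad \sigma_{\lambda a}|_{\Delta_\omega}=\sigma_a|_{\Delta_\omega}\qquad(a\in A) \]
is non-empty. If $\gamma\subset\omega$, conjugation by an element of $J_\omega$ preserves $J_\gamma$. Put
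\[ V=A\times\prod_{\gamma\in\Omega}J_\gamma\times\{\pm1\}^\Omega,\qquad q=|V|/|A|. \]
Define an involution $s_\omega$ of $V$ by $s_\omega(a,(\lambda_\gamma),\eta)=(\lambda_\omega a,(\lambda'_\gamma),\eta')$. Here $\eta'$ is $\eta$ with its $\omega$-coordinate reversed, and
\[ \lambda'_\gamma=\begin{cases}\lambda_\omega\lambda_\gamma\lambda_\omega&\text{if }\gamma\subset\omega,\\ \lambda_\gamma&\text{otherwise.}\end{cases} \]
If $\omega\subsetneq\omega'$, then $s_\omega$ and $s_{\omega'}$ commute. Indeed, both composites send $a$ to $\lambda_{\omega'}\lambda_\omega a$. Both conjugate $\lambda_\gamma$ by $\lambda_{\omega'}\lambda_\omega$ for $\gamma\subset\omega$, conjugate it by $\lambda_{\omega'}$ for the other $\gamma\subset\omega'$, and fix it for the remaining $\gamma$.

Let $\Pi\subset\RR^k$ be the permutahedron. It is a simple polytope with facets $\Pi_\omega$, $\omega\in\Omega$, and a family of facets has a common point exactly when its indices form a chain. Define $B$ as the quotient of $V\times\Pi$ by the identifications
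\[ (v,x)\sim(s_\omega v,x)\qquad (x\in\Pi_\omega). \]

Choose affine functions $l_\omega$ defining the facets, with $\Pi=\{x\mid l_\omega(x)\geq0\text{ for all }\omega\}$, and set
\[ R=\{(x,y)\in\RR^k\times\RR^\Omega\mid y_\omega^2=l_\omega(x)\text{ for all }\omega\}. \]
Since $\Pi$ is simple, $R$ is a compact regular level set, and so it is stably parallelizable. Map $B$ to $R$ by $y_\omega=\eta_\omega\sqrt{l_\omega(x)}$. For each $x$, the involutions $s_\omega$ with $x\in\Pi_\omega$ commute, and the group they generate acts freely on $\{\pm1\}^\Omega$. Thus the copies of $\Pi$ around a point of $B$ correspond bijectively to those around its image, and $B\to R$ is a finite covering. This makes $B$ a closed stably parallelizable smooth manifold.

Next define $\rho\colon\Pi\to\Delta^k$, linearly on the barycentric subdivision. Send the barycenter of $\Pi$ to that of $\Delta^k$. For $\omega_1\subsetneq\dots\subsetneq\omega_j$, send the barycenter of $\Pi_{\omega_1}\cap\dots\cap\Pi_{\omega_j}$ to that of $\Delta_{\omega_1}$. Then $\rho(\Pi_\omega)\subset\Delta_\omega$. Exactly one top simplex maps onto each top simplex of the subdivision of $\Delta^k$, so we can orient $\Pi$ to give $\rho$ degree one.

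For $v\in V$ with first coordinate $a$, orient $\{v\}\times\Pi$ by the sign $\epsilon_a$, and put $f(v,x)=\sigma_a(\rho(x))$. By the definition of $J_\omega$, these orientations are coherent and $f$ is well defined on $B$. Each $a$ occurs $q$ times, so $f_*[B]=q[z]$. The faces of the $q|A|$ copies of $\Pi$ give a CW structure on $B$. We may therefore take $D_k$ to be $(k+1)!$ times the number of faces of $\Pi$.
\end{proof}

\subsection{Calculation of the signature}\label{sec:calc}
Let $\alpha_n$ be the coefficient of $x^{n+1}$ in $x/\tanh x$ if $n$ is odd, and in
\[ \frac{x\tanh(x/2)}{\tanh x}=\frac x2\Bigl(1+\tanh^2\frac x2\Bigr)=x-x\frac{d}{dx}\tanh\frac x2 \]
if $n\geq2$ is even. In terms of the Bernoulli numbers $\mathrm B_j$,
\[ \alpha_n=\frac{2^{n+1}\mathrm B_{n+1}}{(n+1)!}\quad(n\text{ odd}),\qquad
\alpha_n=-\frac{2(n+1)(2^{n+2}-1)\mathrm B_{n+2}}{(n+2)!}\quad(n\text{ even}). \]
In particular $\alpha_n\neq0$ for all $n\geq1$. The first values are $\alpha_1=1/3$ and $\alpha_2=1/8$.

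\begin{lem}\label{lem:calc}
In the setting of Lemma \ref{lem:cover}, suppose that $B$ is stably parallelizable of dimension $2n$. Then
\[ \alpha_n\langle\kappa_n,[B]\rangle=\begin{cases}\sign(E)&\text{if $n$ is odd},\\ d^{-1}\sign(\tau,Y)&\text{if $n$ is even}.\end{cases} \]
\end{lem}
\begin{proof}
The tangent bundle of $E$ is stably isomorphic to the vertical tangent bundle, so $L(E)=e/\tanh e$. Also $\langle e^{n+1},[E]\rangle=\langle\kappa_n,[B]\rangle$. If $n$ is odd, then $\dim E=2n+2$ is divisible by four, and the first formula of Theorem \ref{thm:sign} gives the result.

If $n$ is even, then $\dim Y=2n+4$ is divisible by four. By Lemma \ref{lem:cover}(2), we have $L(F)=p^*L(E)$, and the normal Euler class of $F$ is $p^*e/2$. The second formula of Theorem \ref{thm:sign} gives
\[ \sign(\tau,Y)=d\Bigl\langle\frac{e}{\tanh e}\tanh\frac e2,[E]\Bigr\rangle=d\,\alpha_n\langle e^{n+1},[E]\rangle. \qedhere \]
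\end{proof}

\subsection{Proof of the key lemma}\label{sec:key}

\begin{proof}[Proof of Lemma \ref{lem:key}]
Let $B$ be a closed connected oriented stably parallelizable smooth $2n$-manifold with a map $f\colon B\to BG$. Take a smooth bundle $E\to B$ with monodromy $\theta\circ f_*$, and let $Y$ and $F$ be as in Lemma \ref{lem:cover}.

The surface $\Sigma$ has a CW structure with $2g+2$ cells, and the once-punctured surface is homotopy equivalent to a complex with $2g+1$ cells. By \eqref{eq:cells},
\[ \nu(E)\leq(2g+2)\,\nu(B),\qquad \nu(X_2(E))\leq(2g+1)(2g+2)\,\nu(B). \]
In particular $b(E)\leq3g\,\nu(B)$. The Gysin sequence of $F\subset Y$ and Lemma \ref{lem:cover} give
\begin{align*}
b(Y)&\leq b(Y\setminus F)+b(F)\leq 2d\,\nu(X_2(E))+d\,\nu(E)\\
&\leq d\,(2g+2)(4g+3)\,\nu(B)\leq18\,d\,g^2\,\nu(B).
\end{align*}
These bounds do not depend on the monodromy. By Lemma \ref{lem:calc}, for either parity of $n$,
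\begin{equation}\label{eq:estimate}
|\langle f^*\theta^*\kappa_n,[B]\rangle|\leq\frac{18}{|\alpha_n|}\,g^{m(n)}\,\nu(B).
\end{equation}
Summing over components, we see that \eqref{eq:estimate} also holds for disconnected $B$.

Now let $z$ be a non-zero integral $2n$-cycle in $BG$, and take $B$, $f$ and $q$ from Lemma \ref{lem:real}. Then \eqref{eq:estimate} yields
\[ q\,|\langle\theta^*\kappa_n,z\rangle|\leq\frac{18}{|\alpha_n|}\,g^{m(n)}D_{2n}\,q\,|z|_1. \]
The lemma follows with $C_n=18D_{2n}/|\alpha_n|$.
\end{proof}

\section{The case of other surfaces and other classes}

\subsection{Marked and non-orientable surfaces}

\begin{proof}[Proof of Theorem \ref{thm:other}]
The classes $\kappa_n$ on $\Mod_{g,r}$ are pulled back from $\Mod_g$, so they are bounded by Theorem \ref{thm:main}. Each $\psi_i$ is pulled back from $\Mod_{g,1}$. There it is, up to sign, the Euler class of the action on the circle at infinity, which is bounded \cite{Mor88}. These classes generate the stable cohomology \cite{MW,Looijenga}.

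Every diffeomorphism of $N_h$ has a unique orientation-preserving lift to the orientation cover $\Sigma_{h-1}$. The resulting homomorphism $\Mod(N_h)\to\Mod_{h-1}$ pulls $\kappa_{2n}$ back to $2\zeta_n$ \cite{ERW}. Thus $\zeta_n$ is bounded. These classes generate the stable cohomology \cite{Wahl08}. Since bounded classes form a ring, the theorem follows.
\end{proof}

\subsection{Unstable classes}
Write $\Gamma=\Mod_{g,r}$ and $\M=\M_{g,r}=\mathcal T/\Gamma$, where $\mathcal T$ is the Teichm\"uller space. We use the following form of Gromov's vanishing theorem.

\begin{thm}[{see \cite{LS}}]\label{thm:nerve}
Let $\mathcal U$ be an open cover of a connected CW complex $Z$. Suppose that all non-empty finite intersections of members of $\mathcal U$ are path-connected, and that the fundamental group of each member has amenable image in $\pi_1(Z)$. Then every bounded class on $Z$ is pulled back from the nerve of $\mathcal U$ by the nerve map.
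\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:unstable}\textup{(1)}]
Consider the natural map from $B\Gamma=\mathcal T\times_\Gamma E\Gamma$ to $\M\subset\Mbar$. The space $\Mbar$ is covered by orbifold charts that are finite quotients of polydisks, in which the boundary is a union of coordinate hyperplanes. The part of such a chart lying in $\M$ has virtually abelian orbifold fundamental group.

Triangulate $\Mbar$ so that the open star of each vertex lies in a chart. Let $\mathcal U$ consist of the preimages of these stars in $B\Gamma$. A non-empty intersection of open stars is connected, and it remains non-empty and connected when the boundary divisor is removed. Its preimage in $B\Gamma$ is therefore path-connected. So Theorem \ref{thm:nerve} applies. The nerve of $\mathcal U$ is the chosen triangulation, and the map $B\Gamma\to\Mbar$ is a nerve map.
\end{proof}

For the second part we use the barycenter method of \cite{BCG}, localized as in \cite{CW}. Give $\mathcal T$ the Weil--Petersson metric. By \cite{Wol86,Wol87}, it is negatively curved, each exponential map is a diffeomorphism from its domain onto $\mathcal T$, and $\mathcal T$ is exhausted by compact convex sets.

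\begin{proof}[Proof of Theorem \ref{thm:unstable}\textup{(2)}]
Represent the class by a closed $\Gamma$-invariant $k$-form $\xi$ on $\mathcal T$ whose support $Q$ is compact modulo $\Gamma$. For $p\in\mathcal T$, put $f_p=(1+\operatorname{dist}(p,\cdot)^2)^{1/2}$. This smooth function has positive definite Hessian. We claim that there is $c>0$ such that, for all $p\in\mathcal T$ and at every $x\in Q$,
\begin{equation}\label{eq:hess}
df_p=t\,u,\qquad \Hess f_p\geq c\,(I-u\otimes u)
\end{equation}
for some unit covector $u$ and some $t\in[0,1]$. Here $I$ denotes the metric.

Choose $\delta\in(0,1]$ and $\mu>0$ such that the curvature is at most $-\mu^2$ on the $\delta$-neighborhood of $Q$. Write $s=\operatorname{dist}(p,\cdot)$, and take $u=ds$ (any unit covector if $x=p$). On $\ker u$ we always have $\Hess s\geq s^{-1}I$. If $s(x)\geq\delta$, Riccati comparison along the last segment of length $\delta$ gives $\Hess s\geq\mu\tanh(\mu\delta)I$ there. Since $\Hess f_p\geq s(1+s^2)^{-1/2}\Hess s$, these two estimates prove \eqref{eq:hess}.

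Given $p_0,\dots,p_k\in\mathcal T$ and a unit vector $a\in\RR^{k+1}$ with non-negative entries, put $\Phi_a=\sum a_i^2f_{p_i}$. Minimize $\Phi_a$ on a compact convex set containing the $p_i$. At the minimum, the derivative in the direction of each $p_i$ is non-negative, while $-\nabla\Phi_a$ is a non-negative combination of these directions. So the minimum is a critical point $x(a)$. By strict convexity it is the only critical point, and it depends smoothly on $a$. The simplices $a\mapsto x(a)$ are equivariant and compatible with faces. Integrating $\xi$ over those with vertices in one $\Gamma$-orbit gives a group cocycle representing $[\xi]$.

It suffices to bound the Jacobian $J$ of $a\mapsto x(a)$ at points where $x(a)\in Q$ and $J\neq0$. Let $u_i$ be given by \eqref{eq:hess} for $p_i$, and put $\Theta=\sum a_i^2u_i\otimes u_i$. Differentiating the equation $d\Phi_a=0$ gives
\[ |\Hess\Phi_a(dx(\dot a),v)|=2\Bigl|\sum_i a_i\dot a_i\,df_{p_i}(v)\Bigr|\leq2|\dot a|\,\Theta(v,v)^{1/2}. \]
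Let $h_1\geq\dots\geq h_k$ be the eigenvalues of $\Theta$ restricted to the image $U$ of $dx$. Their sum is at most one. By \eqref{eq:hess} and Hadamard's inequality,
\[ c^kJ\prod_j(1-h_j)\leq J\det(\Hess\Phi_a|_U)\leq2^k\prod_jh_j^{1/2}. \]
The middle term is positive, so all $h_j$ are positive. For $j\geq2$ we have $1-h_j\geq1/2$. Since $k\geq3$, we also have $1-h_1\geq h_2+h_3\geq\prod_jh_j^{1/2}$. Hence $J\leq(4/c)^k$, and the cocycle is bounded.
\end{proof}

\subsection{Remaining proof}

\begin{proof}[Proof of Corollary \ref{cor:unstable}]
For $2\leq g\leq7$, the cohomology of $\Mbar_g$ is tautological \cite{CL}, so its restriction to $\M_g$ consists of the polynomials in the $\kappa_n$. The first assertion follows from Theorems \ref{thm:main} and \ref{thm:unstable}(1).

For $g=3$, $g=5$ and $g\geq7$, the mixed Hodge structure on $H^{4g-6}(\M_g)$ has a non-zero quotient of weight $6g-6$ \cite{CGP}. The image of $H^{4g-6}(\Mbar_g)$ has weight $4g-6$, so it is a proper subspace. By Theorem \ref{thm:unstable}(1), every class outside it is unbounded.
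\end{proof}

\end{document}
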